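\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\setdif}{\smallsetminus}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CP}{\C P^2}
\newcommand{\CPb}{\overline{\C P}{}^2}
\newcommand{\RP}[1]{\R P^{#1}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\vol}{\mathrm{vol}}
\begin{document}
\title{Hyperbolic monopoles and the geography of anti-self-dual metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
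\begin{abstract}
I construct compact anti-self-dual $4$-manifolds from abelian monopoles on
closed hyperbolic $3$-orbifolds. From this, it follows that $j\CP\#k\CPb$
admits an anti-self-dual metric whenever $2\chi+3\tau<0$, as does every simply
connected elliptic surface after a single blow-up. Every simply connected
smooth $4$-manifold with $2\chi+3\tau\leq0$ (satisfying the $11/8$ inequality
if it is spin) is homeomorphic to an anti-self-dual one. I end by finding
anti-self-dual metrics on infinitely many exotic K3 surfaces.
\end{abstract}
\maketitle

\section{Introduction}

In~\cite{Cal}, Calderbank identified the solutions of the $\SU(\infty)$ Toda
equation on a given three dimensional Einstein-Weyl space with the parallel
sections of a rank four connection, which is flat exactly when the space has
constant curvature. Much of the interest in these spaces comes from four
dimensions. By the Jones-Tod correspondence~\cite{JT}, an abelian monopole on
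an Einstein-Weyl space determines a conformal structure which is
\textit{anti-self-dual}, meaning that $W^+=0$, and a Toda solution picks out a
scalar-flat K\"ahler metric in the conformal class. Over a hyperbolic
$3$-manifold $(B,g_B)$ one obtains the Ansatz of LeBrun~\cite{L91}: the metric
\begin{equation}\label{ansatz}
g=Vg_B+V^{-1}\omega^2,\qquad d\omega={*dV},\quad V>0,
\end{equation}
is anti-self-dual for the orientation $\vol_B\wedge\omega$.

The question behind such constructions is which compact $4$-manifolds admit
anti-self-dual metrics. Taubes~\cite{T92} proved that $M\#k\CPb$ always does
if $k$ is large enough, but gave no explicit bound for $k$. In the simply
connected case, the specific manifolds previously known to carry such metrics
are, to my knowledge, the following, together with some of their connected
sums. There are $S^4$, the K3 surface and $k\CPb$
\cite{Poon,DF,Floer,L91,Joyce}. Donaldson and Friedman~\cite{DF} obtained
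$n\,\mathrm{K3}\#k\CPb$ for $k\geq2n+1$. LeBrun and Singer~\cite{LS} obtained
$j\CP\#k\CPb$ for $k\geq14j$, and Rollin and Singer~\cite{RS} obtained
$\CP\#k\CPb$ for $k\geq10$.

In this paper I construct anti-self-dual metrics throughout the range
$2\chi+3\tau\leq0$, where $\chi$ is the Euler characteristic and $\tau$ is the
signature. Let $\iota$ be an involution with isolated fixed points on a closed
oriented $3$-manifold $N$, and let $X(N)$ be the resolution of
$(N\times S^1)/(\iota,-1)$, so that $X(T^3)$ is the Kummer surface. The main
result, Theorem~\ref{main}, is that if $b_1(X(N))=0$, then $X(N)\#\CPb$ always
admits an anti-self-dual metric, and that $X(N)$ itself does if $N$ is
hyperbolic. This has the following consequences.
\begin{enumerate}
\item $j\CP\#k\CPb$ admits an anti-self-dual metric whenever $k\geq5j+5$,
that is, whenever $2\chi+3\tau<0$.
\item So does every simply connected compact complex surface with $c_1^2<0$
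which is not of general type, for instance $\mathrm{K3}\#\CPb$.
\item Every closed simply connected smooth $4$-manifold with
$2\chi+3\tau\leq0$ is homeomorphic to an anti-self-dual manifold, provided that
$b_2\geq\frac{11}8|\tau|$ in the spin case.
\item Infinitely many pairwise nondiffeomorphic manifolds homeomorphic to K3
admit anti-self-dual metrics.
\end{enumerate}
On the line $2\chi+3\tau=0$ I do not obtain the standard smooth structures. In
particular I do not decide whether $\CP\#9\CPb$ itself is anti-self-dual.

The method is to use~\eqref{ansatz} over a \textit{closed} hyperbolic orbifold,
where Toda solutions exist locally but not globally. The function $V$ must then
have a negative pole if it has a positive one, and I fill in the negative pole
with the Atiyah-Hitchin metric. This device is due to Sen~\cite{Sen}, and
Foscolo~\cite{Fos} used it over $T^3/{\pm1}$ to construct collapsing
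hyperK\"ahler metrics on K3. Kleinian groups of infinite covolume were used to
build anti-self-dual manifolds in~\cite{Kim,L04,LM}. There are two further
observations here. First, over a closed hyperbolic orbifold with $b_1=0$ the
gluing problem is unobstructed. Second, \textit{any} base can be made
hyperbolic by introducing a cone angle $\pi$ along a knot, and if a pole of $V$
lies on the knot, the effect on the $4$-manifold is just one blow-up.

Sections~\ref{lin} and~\ref{mon} contain the analysis, and the main theorem is
proved in section~\ref{kum}. The consequences are derived in the final section.

Manifolds and orbifolds of dimension four are oriented, and $S^1=\R/2\pi\Z$ is
also viewed as the unit circle in $\C$. I write $T_k$ for the disc bundle over
$S^2$ of Euler number $-k$. An orbifold point is \textit{of scalar type} if it
is modelled, with its orientation, on $\C^2/\langle e^{2\pi i/k}\rangle$.
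Replacing a neighbourhood of each such point of $M$ by $T_k$ gives the
\textit{resolution} $\widehat M$. Every orientation preserving diffeomorphism
of $\partial T_k$ extends over $T_k$, by~\cite{Bon}, so filling in a boundary
with $T_k$ involves no choices.

\section{The linearised equation}\label{lin}

Let $Z$ be a section of the bundle $S^2_0\Lambda^+$ of algebraic self-dual Weyl
tensors on a Riemannian $4$-orbifold, and let $\cD^*Z$ be the symmetric part of
\begin{equation}\label{Dstar}
\nabla^c\nabla^dZ_{acbd}+\tfrac12\mathrm{Ric}^{cd}Z_{acbd}.
\end{equation}
Up to a nonzero constant, the formal adjoint $\cD$ of $\cD^*$ is the
linearisation of $W^+$ on tracefree variations of the metric. (The bundles of
nearby metrics are identified using the symmetric square root. The statement
holds on any background, since no term of the form $W^\pm*\dot g$ can take
values in $S^2_0\Lambda^+$.) On a hyperK\"ahler background, $S^2_0\Lambda^+$ is
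flat and
\begin{equation}\label{bilap}
\cD\cD^*=c\,(\nabla^*\nabla)^2
\end{equation}
for a constant $c>0$: see~\cite{Itoh}. In particular $\cD^*$ has injective
symbol.

A compact anti-self-dual orbifold is \textit{unobstructed} if $\ker\cD^*=0$. I
shall use the connected sum theorem in the following form.

\begin{thm}[\cite{DF,Floer,LS,KS}, see also~\cite{AV}]\label{sum}
Let $M_1,\ldots,M_n$ be compact unobstructed anti-self-dual orbifolds whose
singular points are all of scalar type. Then for every $l\geq0$,
$\widehat M_1\#\cdots\#\widehat M_n\#l\CPb$ admits anti-self-dual conformal
structures. As the necks shrink, these converge to the given structures away
from the gluing points.
\end{thm}

The pieces attached to the $M_i$ are the conformal compactifications of the ALE
scalar-flat K\"ahler metrics on $\mathcal O(-k)$ of~\cite{L88}, which are
unobstructed by~\cite{LM}.

Hyperbolic geometry enters through the next result. Ache and
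Viaclovsky~\cite{AV} analysed $\cD^*$ on cylinders of this kind in detail; the
case needed here has a short proof. An isometry of an oriented $3$-manifold $B$
will act on $B\times\R$ by $t\mapsto\pm t$ on the second factor, with the sign
which preserves the orientation of the product.

\begin{prop}\label{vanish}
Let $G$ be a finite group of isometries of a closed oriented hyperbolic
$3$-manifold $B$, with $H^1(B,\R)^G=0$. Then any solution of $\cD^*Z=0$ on
$B\times\R$ which is $G$-invariant and independent of $t$ is zero.
\end{prop}
\begin{proof}
In an oriented orthonormal coframe $e^i$ of $B$, write
$Z=\zeta_{ij}\,\omega^i\otimes\omega^j$ with $\omega^i=e^i\wedge dt+{*e^i}$.
Then $\zeta$ is a $G$-invariant symmetric tracefree tensor on $B$. The product
is conformally flat, so~\eqref{Dstar} is already symmetric. Put
$\alpha_j=\nabla_i\zeta_{ij}$. Since $\mathrm{Ric}=-2g_B$, the $tt$, $it$ and
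$ij$ components of the equation are
\[
d^*\alpha=0,\qquad d\alpha=0,\qquad
\epsilon_{ikm}\epsilon_{jln}\nabla_k\nabla_l\zeta_{mn}+\zeta_{ij}=0.
\]
Thus $\alpha$ is an invariant harmonic $1$-form, and so it vanishes. Hence
$b_{jm}=\epsilon_{jln}\nabla_l\zeta_{nm}$ is symmetric. Pairing the third
equation with $\zeta$ and integrating by parts gives
$\int_B(|b|^2+|\zeta|^2)=0$.
\end{proof}

\section{Monopoles on closed hyperbolic orbifolds}\label{mon}

I begin with the local models. For $k\in\Z$, there is a circle bundle over
$\R^3\setdif0$ with a connection $\theta_k$ such that $d\theta_k={*dV_k}$,
where $V_k=1+k/(2|y|)$. A circle bundle has \textit{charge} $k$ at a puncture
if it is locally isomorphic to this one. The Gibbons-Hawking metric
$g_k=V_k|dy|^2+V_k^{-1}\theta_k^2$ is hyperK\"ahler where $V_k>0$.

If $k>0$, then $g_k$ is completed by adding a point, and the result is a
$\Z_k$ quotient of the Taub-NUT metric on $\C^2$. The circle acts by
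$(e^{it/k}z_1,e^{-it/k}z_2)$, and $y_1+iy_2$ is a multiple of $z_1z_2$.

For $k=-2$, I use the simply connected double cover $\cA$ of the Atiyah-Hitchin
manifold, which is complete and hyperK\"ahler. It has the following
properties~\cite{AH,GM} (see also~\cite{Fos}). Outside a compact set, $\cA$ is
the quotient of the charge $-2$ bundle by an involution which covers
$y\mapsto-y$ and reverses $\theta_{-2}$. There its metric differs from $g_{-2}$
by an exponentially decaying tensor, and likewise for all derivatives. As an
oriented manifold, $\cA$ is the interior of $T_4$, with principal $\SU(2)$
orbits $\SU(2)/\langle\mathbf i\rangle$, where $\mathbf i,\mathbf j$ are
orthogonal imaginary unit quaternions. The normal circles of the zero section
are the cosets of $\{e^{t\mathbf i}\}$, and the circle fibres at infinity are
the images of the cosets of $\{e^{t\mathbf j}\}$.

\begin{defn}\label{data}
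\textit{Monopole data} consist of a closed connected oriented hyperbolic
$3$-manifold $B$, a finite group $G$ of isometries with $H^1(B,\R)^G=0$, a
finite $G$-invariant set $S\subset B$, and a principal circle bundle
$P\to B\setdif S$ with a lift of the action of $G$. The orientation preserving
elements of $G$ are required to commute with the circle action, and the others
to invert it. For each $s\in S$, either the charge $k_s$ is positive, or
$k_s=-2$ and the stabiliser of $s$ is $\{\pm1\}\subset\mathrm O(T_sB)$.
\end{defn}

These data determine a compact orbifold $M$, obtained from $P/G$ by adding a
point at each end of positive charge and a copy of $\cA$ at each end of charge
$-2$.

\begin{thm}\label{glue}
For any monopole data, $M$ admits an unobstructed anti-self-dual metric.
\end{thm}

The rest of this section is the proof. Let $r$ be the distance to $S$. The
charges sum to zero by Stokes' theorem, so there is a $G$-invariant harmonic
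function $h$ on $B\setdif S$ such that $h-\frac12k_s\coth r$ is smooth near
each $s\in S$. Choose a connection on $P$ which is $G$-invariant up to the
orientation character. Its curvature differs from $*dh$ by a closed $2$-form
with no flux around $S$. The class of this form therefore lies in $H^2(B,\R)$
and transforms by the orientation character. By Poincar\'e duality the space of
such classes is $H_1(B,\R)^G=0$. Hence there is a connection $\theta$, with the
same invariance, such that $d\theta={*dh}$. For small $\eps>0$,
\begin{equation}\label{bulk}
(1+\eps h)\,g_B+\eps^2(1+\eps h)^{-1}\theta^2
\end{equation}
is of the form~\eqref{ansatz}, and so it is a $G$-invariant anti-self-dual
metric wherever $1+\eps h>0$.

Near $s\in S$, write normal coordinates as $\eps y$. The form
$*d(\frac12k_s\coth r)$ is exactly $d\theta_{k_s}$. So $P$ may be identified
with the model bundle in such a way that $\theta-\theta_{k_s}$ is a smooth
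$1$-form on the ball, with the same invariance under the stabiliser. If
$k_s=-2$, the identification can be chosen to match the involutions, because
two lifts of $y\mapsto-y$ reversing $\theta_{-2}$ differ by a constant rotation
of the fibres, and are conjugate by half of it. For $r\gg\eps$, the
metric~\eqref{bulk} differs from $\eps^2g_{k_s}$ by a tensor whose $m$th
derivative is $O(r^{-m}(r^2+\eps))$.

If $k_s>0$, then~\eqref{bulk} extends as a smooth orbifold metric over the
added point~\cite{L91}. After division by $\eps^2$, it converges smoothly to
$g_{k_s}$ on compact sets, including that point, as one sees by substituting
the Hopf map. If $k_s=-2$, use the metric of $\cA$, multiplied by $\eps^2$,
inside $r=\eps^{1/2}$, and interpolate to~\eqref{bulk} with a cut-off function
on $\eps^{1/2}\leq r\leq2\eps^{1/2}$. This defines a metric $g=g(\eps)$ on $M$.

Fix a smooth positive $G$-invariant function $\tilde r$ on $B\setdif S$, equal
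to $r$ near $S$, and put $\rho=(\tilde r^2+\eps^2)^{1/2}$. Extend $\rho/\eps$
over each copy of $\cA$ by a fixed positive function. Given $\eps_i\to0$ and
$x_i\in M$, rescale $g$ and $\rho$ so that $\rho(x_i)$ becomes $1$. A
subsequence then converges smoothly, up to scale and finite covers, to one of
three limits, according to the behaviour of the unscaled $\rho(x_i)$.
\begin{enumerate}
\item[(a)] If $\rho(x_i)/\eps_i$ is bounded, the limit is $\cA$ or $g_k$ with
$k>0$, and $\rho\sim|y|$ at infinity.
\item[(b)] If $\rho(x_i)\to0$ and $\rho(x_i)/\eps_i\to\infty$, it is the flat
space $(\R^3\setdif0)\times\R$, with $\rho=|y|$.
\item[(c)] If $\rho(x_i)$ is bounded below, it is $(B\setdif S)\times\R$, with
$\rho=\tilde r$.
\end{enumerate}
In (b) and (c), convergence means the following: trivialise $P$ over small open
sets of the base, unwrap the fibre, and rescale its coordinate to give $t$. The
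period of $t$ tends to zero, and so do the transition functions.

It follows that $|\nabla^m\mathrm{Rm}|\leq C_m\rho^{-2-m}$ and
$|\nabla^m\rho|\leq C_m\rho^{1-m}$. Here and below, constants do not depend on
$\eps$. Thus each $x\in M$ has a neighbourhood which is covered by a ball of
fixed radius and bounded geometry for $\rho(x)^{-2}g$. For a tensor $T$, let
$\|T\|_{m,\nu}$ be the supremum over $x$ of $\rho(x)^\nu$ times the scale
invariant H\"older norm
$|T|+\cdots+\rho^m|\nabla^mT|+\rho^{m+1/2}[\nabla^mT]_{1/2}$ on this ball. The
curvature $W^+(g)$ is supported where $\rho$ is comparable to $\eps^{1/2}$, and
there it is $O(\eps\rho^{-2})$, with corresponding bounds for derivatives. Hence
\begin{equation}\label{error}
\|W^+(g)\|_{0,5/2}\leq C\eps^{5/4}.
\end{equation}

\begin{prop}\label{est}
For small $\eps$, the operator $LZ=\cD(\rho^2\cD^*Z)$ is invertible, and
$\|Z\|_{4,1/2}\leq C\|LZ\|_{0,5/2}$.
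\end{prop}
\begin{proof}
Since $L$ is elliptic and formally self-adjoint, it suffices to prove the
estimate. Schauder theory on the covering balls gives
\[
\|Z\|_{4,1/2}\leq C\bigl(\|LZ\|_{0,5/2}+\sup\rho^{1/2}|Z|\bigr).
\]
So if the estimate fails, there are $\eps_i\to0$ and $Z_i$ such that
$\|LZ_i\|_{0,5/2}\to0$, while $\rho^{1/2}|Z_i|$ has maximum value $1$, attained
at some $x_i$. After rescaling, a subsequence converges locally in $C^4$ to a
nonzero solution of $LZ=0$ on one of the limits (a)--(c), with
$|\nabla^mZ|\leq C\rho^{-1/2-m}$ for $m\leq4$. In (b) and (c), $Z$ is
independent of $t$ because the periods tend to zero, and integrals will be
taken over the three dimensional factor. In (c), $Z$ is also $G$-invariant.

I first show that $\cD^*Z=0$. For small $a>0$, let $\beta$ be a cut-off
function of $\rho$, equal to $1$ on $a\leq\rho\leq1/a$ and supported in
$a/2\leq\rho\leq2/a$. Let $A_a$ be the union of the two intervening shells
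(either of which may be empty). On $A_a$, both $\cD^*Z$ and $[\cD^*,\beta]Z$
are $O(\rho^{-5/2})$, and $\int_{A_a}\rho^{-3}$ is bounded in all three cases.
Pairing $LZ=0$ with $\beta Z$ therefore gives
\[
\int\beta\rho^2|\cD^*Z|^2\leq
C\Bigl(\int_{A_a}\rho^2|\cD^*Z|^2\Bigr)^{1/2}\leq C'.
\]
Thus $\rho\,\cD^*Z$ is square integrable. The middle term consequently tends to
zero with $a$, and so $\cD^*Z=0$.

In (a) and (b), equation~\eqref{bilap} now shows that each component $u$ of $Z$
in a parallel frame is biharmonic, with $u=O(\rho^{-1/2})$ and
$\Delta u=O(\rho^{-5/2})$. In (a), the maximum principle gives $\Delta u=0$ and
then $u=0$. The same two conclusions hold in (b), since expansion in spherical
harmonics shows that a harmonic function on $\R^3\setdif0$ bounded by a
nonintegral power of $|y|$ is zero. In (c), cutting off a test section at
distance $a$ from $S$ produces an error $O(a^{-1/2}a^{-2}a^3)$, so $\cD^*Z=0$
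holds weakly across $S$. Hence $Z$ is smooth, and it vanishes by
Proposition~\ref{vanish}. Each case is a contradiction.
\end{proof}

To finish the proof of Theorem~\ref{glue}, put $\Phi(Z)=W^+(g+\rho^2\cD^*Z)$,
and use the norms $\|\cdot\|_{4,1/2}$ and $\|\cdot\|_{0,5/2}$ on its domain and
range. The derivative $d\Phi_0$ is a constant multiple of $L$. Since
$\rho\geq\eps/C$, one has
$\|\rho^2\cD^*Z\|_{2,0}\leq C\eps^{-1/2}\|Z\|_{4,1/2}$. As $W^+$ is a smooth
function of the $2$-jet of the metric, working on the covering balls gives
\[
\|d\Phi_Z-d\Phi_0\|\leq C\eps^{1/2}\qquad\text{for }\|Z\|_{4,1/2}\leq\eps.
\]
By~\eqref{error} and Proposition~\ref{est}, $Z\mapsto Z-d\Phi_0^{-1}\Phi(Z)$ is
a contraction of this ball for small $\eps$. Its fixed point solves the
elliptic equation $\Phi(Z)=0$ and is therefore smooth. At this point $d\Phi_Z$
is still invertible. Hence the linearisation of $W^+$ at the anti-self-dual
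metric $g+\rho^2\cD^*Z$ is surjective, which means that this metric is
unobstructed.\qed

\section{Kummer manifolds and their blow-ups}\label{kum}

Let $N$ be a closed connected oriented $3$-manifold, with a smooth involution
$\iota$ having exactly $n$ fixed points, $0<n<\infty$. Then $\iota$ reverses
orientation, and the quotient of $N\times S^1$ by $(x,t)\mapsto(\iota x,-t)$ is
an oriented orbifold with $2n$ singular points $\C^2/{\pm1}$. I call its
resolution $X(N)$ the \textit{Kummer manifold} of $(N,\iota)$. Since
$t\mapsto-t$ reverses the orientation of the orbifold, one finds that
\begin{equation}\label{numbers}
\chi(X(N))=3n,\qquad\tau(X(N))=-2n,\qquad\pi_1(X(N))=\pi_1(N/\iota),
\end{equation}
where $N/\iota$ is the topological quotient. For the last formula, note that
the orbifold is the double mapping cylinder of two copies of $N\to N/\iota$,
and that this map is onto on $\pi_1$ because $\iota$ has a fixed point.

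\begin{thm}\label{main}
Suppose $b_1(X(N))=0$. Then $X(N)\#k\CPb$ admits an anti-self-dual metric for
every $k\geq1$, and also for $k=0$ if $N$ is hyperbolic. Any connected sum of
these manifolds admits an anti-self-dual metric.
\end{thm}

By Dinkelbach and Leeb~\cite{DL}, a smooth action of a finite group on a closed
hyperbolic $3$-manifold preserves a hyperbolic metric. So if $N$ is hyperbolic,
then $B=N$, $G=\langle\iota\rangle$, $S=\varnothing$ and $P=N\times S^1$ are
monopole data with $\widehat M=X(N)$. In view of Theorems~\ref{glue}
and~\ref{sum}, it remains to find, for arbitrary $N$, monopole data with
$\widehat M\cong X(N)\#\CPb$. This is done in the next three propositions.

The first step is to split a pole off from a fixed point $q$ of $\iota$. Let
$p$ be any point which is not fixed. Choose an invariant ball $\Delta$ centred
at $q$, containing $p$, on which $\iota=-1$. Over
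$\Delta\setdif\{q,p,\iota p\}$ take the circle bundle with charges $-2,1,1$ and
its Euclidean monopole connection. Then $\iota$ lifts to a map reversing the
connection, whose square is a constant rotation. Over $\partial\Delta$ the
bundle is trivial, and the lift is $(x,t)\mapsto(-x,u(x)-t)$ for a real
function $u$. The function $u(-x)-u(x)$ is constant and odd, hence zero. So the
lift is an involution, and replacing $t$ by $t-u/2$ makes it standard over
$\partial\Delta$. Extend it trivially to obtain a circle bundle
$P_0\to N\setdif\{q,p,\iota p\}$ with an involution $\iota$.

Let $X_0$ be the manifold obtained from $P_0/\iota$ by adding a point over $p$,
adding $\cA$ over $q$, and resolving the singular points. The following is the
topological content of Sen's description~\cite{Sen} of the $D_2$ gravitational
instanton.

\begin{prop}\label{split}
$X_0$ is orientedly diffeomorphic to $X(N)$.
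\end{prop}
\begin{proof}
The two manifolds agree except over $\Delta/\iota$. Cutting along the ball
$\Delta\times\{\pi/2\}$ shows that this part of $X(N)$ is the boundary
connected sum $T_2\natural T_2$, with boundary $\RP3\#\RP3$.

The corresponding part of $X_0$ is obtained from $T_4$ by attaching a
$2$-handle, whose core is the disc lying over the radial segment from $p$
towards $q$. The attaching circle $U'$ is a circle fibre at infinity of $\cA$,
and the framing differs by $\pm1$ from the one given by nearby fibres. Now $U'$
is a horizontal lift of a great circle, for the $\SU(2)$-invariant connection
on $\partial T_4\to S^2$, and each hemisphere carries half of the curvature.
Hence if $T_4$ is presented by an unknot $U$ with framing $-4$, then $U'$ is the
parallel copy of $U$ with linking number $-2$.

Let $m$ be the framing of $U'$ in this diagram. For either choice of the sign
$\pm1$, the new boundary is an orientable circle bundle over $\RP2$, so its
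first homology has order $4$. Thus $|4m+4|=4$, and $m$ is $0$ or $-2$. The sign
occurring in $X_0$ gives boundary $\RP3\#\RP3$, whereas the other gives total
charge $-4$ and a boundary with finite fundamental group. So the two signs
realise the two values of $m$. When $m=-2$, sliding $U$ over $U'$ gives two
unlinked unknots with framing $-2$, which is $T_2\natural T_2$. This is
therefore the case which occurs in $X_0$.

Finally, every orientation preserving diffeomorphism of $\RP3\#\RP3$ extends
over $T_2\natural T_2$. Indeed, the essential sphere is unique up to isotopy.
So after an isotopy, and possibly an interchange of the summands, the
diffeomorphism is the identity near this sphere. It then extends over the
separating ball, and over each copy of $T_2$.
\end{proof}

The second step is to make the base hyperbolic. Suppose that $R\subset N$ is an
oriented surface, disjoint from $\iota R$, whose boundary is a knot $K$. The
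Pontryagin-Thom construction gives a map
$\kappa\colon N\setdif(K\cup\iota K)\to S^1$ with
$\kappa\circ\iota=\bar\kappa$, which is an angular coordinate near $K$ and is
equal to $1$ away from $R\cup\iota R$. The completion $B$ of
$\{(x,w):w^2=\kappa(x)\}$ is a double cover of $N$ branched over
$K\cup\iota K$. The group $G=\Z_2\times\Z_2$ acts on it by
\[
\iota(x,w)=(\iota x,\bar w),\qquad\sigma(x,w)=(x,-w).
\]

\begin{prop}\label{knot}
$R$ can be chosen so that $B$ is hyperbolic.
\end{prop}
\begin{proof}
Take a function on $N$ which is odd under $\iota$ and has $0$ as a regular
value. (Make it linear near the fixed points, and use transversality
elsewhere.) Its zero set $F$ divides $N$ into two parts $H$ and $\iota H$. This
property is preserved if $F$ is tubed along an arc in $H$ and along the image
of that arc. If $F$ is disconnected, some such arc joins two of its components.
So I may assume that $F$, and hence $H$, is connected, and that $F$ has genus
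at least two.

A theorem of Myers~\cite{Myers} implies that a proper arc in a compact
connected orientable $3$-manifold with no boundary spheres is homotopic,
relative to its ends, to an arc whose exterior is irreducible, boundary
irreducible, atoroidal and anannular. Remove a solid torus from the interior of
$H$, and apply this to an arc with both ends on the new boundary torus. The
solid torus and a neighbourhood of the resulting arc form a genus two
handlebody in $H$, whose complement $Y$ has the four properties just listed.
This handlebody is a regular neighbourhood of a once-punctured torus $R$.

Cutting the handlebody open along $R$ leaves a collar of its boundary, so its
preimage in $B$ is a product. Hence $B$ consists of four copies of $Y$, glued
along boundary components of genus at least two. These surfaces are
incompressible and $B$ is irreducible. An essential torus in $B$ would yield an
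essential torus or annulus in $Y$, and a Seifert fibration of $B$ would make
$Y$ an interval bundle. So $B$ is hyperbolic by Thurston's theorem for Haken
manifolds~\cite{Th82}.
\end{proof}

The third step combines the first two. Choose $p$ on $K$, and let $P$ be the
pull-back of $P_0$ to $B$. It has charge $2$ over $p$ and $\iota p$, and charge
$-2$ at the two points over $q$, which have stabiliser $\langle\iota\rangle$.
Lift the action of $G$ to $P$ by
\[
\iota(x,w,e)=(\iota x,\bar w,\iota e),\qquad
\sigma(x,w,e)=(x,-w,(-1)\cdot e)\qquad(e\in P_0).
\]
Since $H^1(B,\R)^G=H^1(N/\iota,\R)=0$, these are monopole data for a
$G$-invariant hyperbolic metric on $B$. Let $M$ be the associated orbifold.

\begin{prop}\label{blow}
The singular points of $M$ are of scalar type, and $\widehat M$ is orientedly
diffeomorphic to $X_0\#\CPb$.
\end{prop}
\begin{proof}
The map $(x,w,e)\mapsto w\cdot e$ is $\sigma$-invariant and
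$\iota$-equivariant. It identifies $P/G$ with $P_0/\iota$ away from the knot,
and so it suffices to compare $M$ and $X_0$ over a tubular neighbourhood
$K\times D^2$.

Since $\sigma$ acts freely on $P$, the only singular point of $M$ here lies
over $p$. Before dividing by $\sigma$, this point is $\C^2/{\pm1}$. The lift of
the half-turn about the axis which fixes the fibres over the axis is
$\pm\mathrm{diag}(1,-1)$, while $-1\in S^1$ acts as $\pm\mathrm{diag}(i,-i)$.
Hence $\sigma$ acts as the scalar $\pm i$, and the point is resolved by $T_4$.

Locally along $K$, the rotation of $D^2$ lifts to both spaces, and together
with the circle action it generates a torus action. The orbit space is the
annulus $K\times[0,1]$, and over $K\times(0,1]$ the two torus bundles are
identified. Pass to the infinite cyclic cover of $K$, which the lifts of $p$
divide into arcs indexed by $l\in\Z$. In the lattice of the torus, let $f$ be
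the class of the fibre and $\mu$ a lift of the meridian. Since $P_0$ has charge
$1$ at $p$, the circle which collapses in $X_0$ over the $l$th arc may be taken
to be $\mu+lf$. In $M$, the collapsing circle is traced out when $w$ makes one
turn and $e$ is constant in a local trivialisation. Its image under the above
identification is $2(\mu+lf)\pm f$. After reindexing, the two sequences of
collapsing circles are therefore
\[
X_0:\ \ldots,\ \mu-f,\ \mu,\ \mu+f,\ \ldots\qquad\qquad
M:\ \ldots,\ 2\mu-f,\ 2\mu+f,\ 2\mu+3f,\ \ldots
\]
At each corner, the two adjacent vectors generate the rotations of $z_1$ and
$z_2$, up to a common sign, because their difference generates the circle
action. Blowing up the corner of $X_0$ inserts their sum, and resolving the
corner of $M$ inserts a quarter of their sum. In both cases the result is
\[
\ldots,\ 2\mu-f,\ \mu,\ 2\mu+f,\ \mu+f,\ 2\mu+3f,\ \ldots
\]
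with deck transformation $\mu\mapsto\mu+f$.

By the classification of torus actions~\cite{OR,HS}, the two resulting
manifolds are locally equivariantly diffeomorphic, over a diffeomorphism of the
annulus which matches the labelled edges and is the identity near
$K\times\{1\}$. The obstruction to patching these diffeomorphisms, keeping the
given identification near $K\times\{1\}$, lies in the second cohomology of
$(K\times[0,1],K\times\{1\})$ with coefficients in the lattice. This group is
zero.
\end{proof}

This completes the proof of Theorem~\ref{main}. Geometrically, the preimage of
$K$ in $X_0$ is a sphere with one node, and $M$ is obtained by blowing up the
node and contracting the resulting $(-4)$-sphere. The same configuration occurs
in the description of logarithmic transformations as rational
blowdowns~\cite{FS97}.

\section{Examples}

The standard facts about elliptic surfaces and Seiberg-Witten invariants used
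below may be found in~\cite{GS}, as may Freedman's theorem that a closed simply
connected smooth $4$-manifold is determined up to homeomorphism by $\chi$,
$\tau$ and whether it is spin.

\begin{thm}\label{std}
The following manifolds admit anti-self-dual metrics\textup:
\begin{enumerate}
\item $j\CP\#k\CPb$ for $k\geq5j+5$\textup;
\item every simply connected compact complex surface with $c_1^2<0$ which is
not of general type.
\end{enumerate}
\end{thm}
\begin{proof}
Take $N=S^3$ with $\iota=\mathrm{diag}(1,-1,-1,-1)$. Cutting along
$S^3\times\{\pi/2\}$ displays the orbifold as a connected sum of two copies of
the suspension of $\RP3$. The resolution of each is a simply connected negative
definite manifold with $b_2=2$ and an effective torus action, hence is $2\CPb$
by~\cite{OR}. So $X(S^3)=4\CPb$.

Next, join two manifolds with involution $N'$ and $N''$ by a pair of necks
interchanged by $\iota$. The new Kummer manifold is obtained by gluing $X(N')$
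and $X(N'')$ along neighbourhoods of circles. If both are simply connected,
these circles are unknotted, and the result is the connected sum of $X(N')$,
$X(N'')$ and an $S^2$-bundle over $S^2$. A chain of $j+1$ copies of $S^3$
therefore gives a manifold $N_j$ with
\[
X(N_j)=j\CP\#(5j+4)\CPb,
\]
and (1) follows from Theorem~\ref{main}.

Now take $N=\Sigma\times S^1$, where $\Sigma$ has genus $m-1$ and $\iota$ is
the product of the hyperelliptic involution and a reflection. Then $X(N)$ is
the elliptic surface $E(m)$, with $2m$ fibres of type $I_0^*$. Dehn surgery
with coefficient $a$ on a generic circle $\{x\}\times S^1$, together with the
mirror surgery on its image, performs a logarithmic transformation of
multiplicity $a$ on $X(N)$. So all the surfaces $E(m)_{a,b}$ are Kummer
manifolds. By the Enriques-Kodaira classification and the smooth classification
of elliptic surfaces, any surface in (2) is diffeomorphic to
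$E(m)_{a,b}\#k\CPb$ with $a,b$ coprime and $k\geq1$.
\end{proof}

To avoid the blow-up, I shall make $N$ hyperbolic without changing the
homeomorphism type of $X(N)$. Let $F\subset N$ be a closed connected oriented
invariant surface whose two sides are interchanged by $\iota$, and let $\psi$
be an orientation preserving diffeomorphism of $F$. Cut $N$ along a parallel
copy of $F$, reglue by $\psi$, and do the same symmetrically on the other side.
Call the result $N_\psi$. I say that $\psi$ is \textit{admissible} if it acts
trivially on $H_1(F,\Z)$ and preserves the homomorphism
$\pi_1(F)\to\pi_1(F/\iota)$ up to conjugacy. Admissible maps form a group.

\begin{prop}\label{reglue}
If $X(N)$ is simply connected and $\psi$ is admissible, then $X(N_\psi)$ is
homeomorphic to $X(N)$.
\end{prop}
\begin{proof}
By van Kampen's theorem, $\pi_1(N_\psi/\iota)\cong\pi_1(N/\iota)$.
So~\eqref{numbers} shows that $X(N_\psi)$ is simply connected, with the same
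$\chi$ and $\tau$. It is obtained from $X(N)$ by regluing along $F\times S^1$
by $\psi\times\mathrm{id}$. This map fixes every spin structure, because spin
structures on $F$ are quadratic forms on $H_1(F,\Z_2)$. Hence one manifold is
spin if and only if the other is.
\end{proof}

I use Thurston's theory of the action of mapping classes on the sphere $\PML$
of projective measured laminations on $F$~\cite{Th88,FM}. A pseudo-Anosov map
$\phi$ has two fixed points $\lambda^\pm$, and $\phi^{\pm l}\to\lambda^\pm$ as
$l\to\infty$, uniformly on compact subsets of $\PML\setdif\{\lambda^\mp\}$. The
only point of $\PML$ having zero intersection with $\lambda^+$ is $\lambda^+$
itself.

\begin{thm}\label{geog}
Let $X$ be a closed simply connected smooth $4$-manifold with
$2\chi+3\tau\leq0$. If $X$ is spin, suppose that $b_2\geq\frac{11}8|\tau|$.
Then $X$ is orientedly homeomorphic to a manifold with an anti-self-dual
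metric.
\end{thm}
\begin{proof}
The first inequality says that $b_-\geq5b_++4$. So if $X$ is not spin, it is
homeomorphic to $X(N_j)\#k\CPb$ for some $j,k\geq0$. If $X$ is spin, then
$\tau=-16m$ and $3m\leq b_+\leq4m-1$. In this case $X$ is homeomorphic to a
connected sum of $4m-b_+$ surfaces $E(2m_i)$ with $\sum m_i=m$. By
Theorem~\ref{main} and Proposition~\ref{reglue}, it suffices to find an
admissible $\psi$ with $N_\psi$ hyperbolic, when $N$ is $N_j$ or
$\Sigma\times S^1$.

Both have an invariant Heegaard surface, with its sides interchanged, whose
quotient is a sphere. For $N_j$, centre the necks on great $2$-spheres through
the fixed points, and join these spheres along the necks. This gives a Heegaard
surface of genus $j$ with $2j+2$ fixed points. If $\Sigma$ has genus $\gamma$,
it is a union of two planar surfaces interchanged by the hyperelliptic
involution. So it has an odd Morse function $u$ with a single local maximum, of
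value $2$, and with saddle values in $(-1,1)$. The zero set of $u+\sin s$ in
$\Sigma\times S^1$ is a Heegaard surface of genus $2\gamma+1$ with $4\gamma+4$
fixed points.

In either case, stabilise symmetrically by two handles to obtain a Heegaard
surface $F$ whose quotient is a torus. Then every element of the Torelli group
of $F$ is admissible.

Let $\cM\subset\PML$ be the closure of the set of curves bounding discs in one
of the handlebodies. It is nowhere dense~\cite{Masur}. Also $\iota$ acts
nontrivially on $\PML$, since it is not the hyperelliptic involution in genus
two. So the points outside $\cM$ which are moved by $\iota$ form a nonempty
open set. The Torelli group is normal and contains a pseudo-Anosov map $\phi$.
Conjugating by a high power of an independent pseudo-Anosov map whose
attracting point is in this open set, I may assume that it contains both
$\lambda^\pm$.

Take $\psi=\phi^l$. The disc sets of the Heegaard splitting of $N_\psi$ lie in
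$\phi^l\cM$ and $\iota\phi^l\cM$, which converge to $\lambda^+$ and
$\iota\lambda^+$. Suppose that, for infinitely many $l$, some essential curve
is disjoint from a member of each disc set. A limit of these curves has zero
intersection with both $\lambda^+$ and $\iota\lambda^+$, which is impossible.
Thus the splitting has distance at least three for large $l$; this argument
goes back to Kobayashi and Luo (see~\cite{Hempel}). By~\cite{Hempel} and the
geometrisation theorem, $N_\psi$ is hyperbolic.
\end{proof}

Fibred $3$-manifolds give some control over the smooth structure as well.

\begin{thm}\label{K3}
There are infinitely many pairwise nondiffeomorphic manifolds, homeomorphic to
the K3 surface, which admit anti-self-dual metrics.
\end{thm}
\begin{proof}
In $T^3=T^2\times S^1$, with $\iota=-1$, replace a solid torus $D^2\times S^1$,
disjoint from its image, by the exterior of a fibred knot of genus $m\geq1$, so
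that the Seifert surfaces replace the discs. Do the same symmetrically on the
image, and call the result $N$. Then $X(N)$ is a Fintushel-Stern knot surgery
on K3, and so it is homeomorphic to K3~\cite{FS98}.

The manifold $N$ fibres over $S^1$ with fibre $F$ of genus $2m+1$, and $\iota$
covers $s\mapsto-s$. Trivialise the fibration over $[0,\pi]$, respecting the
three pieces of $N$. Then $\iota$ induces involutions $\iota_0,\iota_1$ of $F$
at the two ends, and the monodromy of $N_\psi$ is
$\iota_0\psi\iota_1\psi^{-1}$.

Let $c\subset F$ be the boundary of one Seifert surface. It separates $F$, and
bounds a disc in $F/\iota_0$, so the Dehn twist $\delta_c$ is admissible. The
same is true for the image $c'$ of $c$ under any map commuting with $\iota_0$.
Using a high power of a pseudo-Anosov map lifted from the orbifold $F/\iota_0$,
one can arrange that $c$ and $c'$ fill $F$. Then
$\phi=\delta_c\delta_{c'}^{-1}$ is pseudo-Anosov~\cite{Th88}. Conjugating it by
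a high power of $\delta_c$ brings $\lambda^\pm$ arbitrarily close to $c$. Both
involutions move $c$ to the boundary of the other Seifert surface, so I may
assume that $\iota_0\lambda^+\neq\lambda^+$ and
$\iota_1\lambda^-\neq\lambda^-$.

Choose an open neighbourhood $\Omega$ of $\lambda^+$ whose closure is disjoint
from that of $\iota_0\Omega$. For large $l$, the map
$\vartheta=\iota_0\phi^l\iota_1\phi^{-l}$ sends $\PML\setdif\Omega$ into
$\iota_0\Omega$. Hence it has infinite order. Also its fixed points lie in
$\Omega\cup\iota_0\Omega$, so none of them is fixed by $\iota_0$. Since
$\iota_0$ conjugates $\vartheta$ to its inverse, it follows that the canonical
reduction system of $\vartheta$ is empty. So $\vartheta$ is pseudo-Anosov, and
$N_\psi$ is hyperbolic for $\psi=\phi^l$~\cite{Th82}. Thus $X_m=X(N_\psi)$ is
anti-self-dual and homeomorphic to K3.

It remains to distinguish the $X_m$. Let $\eta$ be a closed $\iota$-invariant
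$2$-form on $N_\psi$ which is positive on the fibres. Then $\eta+ds\wedge dt$
is an invariant symplectic form on $N_\psi\times S^1$, whose first Chern class
is the Euler class $e$ of the vertical tangent bundle. The resolution $X_m$ is
symplectic and crepant. By Taubes~\cite{T94}, $c_1(X_m)$ is a Seiberg-Witten
basic class, and it is nonzero because its value on $F$ is $-4m$.

On $N$, the vertical tangent bundle is trivialised over the part coming from
$T^3$. Its relative Euler class on each knot exterior is $-2m$ times a
generator of the relative second cohomology. So it has a $2m$th root. Twists
along separating curves fix every root of $TF$ up to isomorphism~\cite{Sipe},
so this root can be reglued, and $e$ is divisible by $2m$ on $N_\psi$ too. The
blow-up of $N_\psi\times S^1$ at the fixed points is a branched double cover of
$X_m$, on which $c_1(X_m)$ pulls back to $e$. Applying the transfer,
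$2c_1(X_m)$ is divisible by $2m$. Hence $X_m$ has a nonzero basic class
divisible by $m$. A given smooth manifold has only finitely many basic classes,
so it is diffeomorphic to only finitely many $X_m$.
\end{proof}

The case $j=0$ in the proof of Theorem~\ref{geog} deserves a final comment.
When $N$ is hyperbolic, the orbifold metric being resolved is the product
$g_B+\eps^2dt^2$, of scalar curvature $-6$. Some function vanishing near the
singular points has negative Yamabe quotient, so the structures given by
Theorem~\ref{sum} have negative Yamabe constant once the necks are small. On
$4\CPb$, those of~\cite{L91} have positive Yamabe constant. The value zero
cannot occur there: since $2\chi+3\tau=0$, a scalar-flat anti-self-dual metric
would be Ricci-flat, and hence hyperK\"ahler. So either $4\CPb$ has an exotic
smooth structure, or its moduli space of anti-self-dual conformal structures is
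disconnected. I do not know which alternative holds.

\end{document}
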